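\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\hh}{\mathsf h}\newcommand{\HH}{\mathsf H}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Serre's bounded defect problem in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over every finite field $\F_q$ there is a smooth curve of genus three with at least $q+1+3\lfloor2\sqrt q\rfloor-72$ rational points. This answers, in genus three, a question asked by Serre in 1985. We also show that the Hasse--Weil--Serre bound is attained in genus three for a set of primes of lower density at least $11/72$, and for every square $q$ of characteristic at least $7$. In particular, superspecial hyperelliptic curves of genus three exist in every characteristic $p\ge7$. Corresponding results follow for singular curves and the Aubry--Perret bound. The main tool is a one-parameter family of hyperelliptic curves whose Jacobians are isogenous to the cube of a varying elliptic curve.
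\end{abstract}

\maketitle

\section{Introduction}

Curves are projective and geometrically irreducible, and smooth unless stated otherwise. Let $q$ be a power of a prime $p$, put $m=\lfloor 2\sqrt q\rfloor$, and let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\F_q$. The Hasse--Weil--Serre bound is
\[
N_q(g)\le q+1+gm .
\]
A possibly singular curve of geometric genus $g$ and arithmetic genus $\pi$ has at most $q+1+gm+\pi-g$ rational points \cite{AP}. Hilario, Salom\~ao and Martins \cite{HSM} construct singular curves attaining this second bound from hyperelliptic curves attaining the first. By \cite{AI}, the second bound can be attained only when the first is. So for smooth and singular curves alike, the basic question is how close $N_q(g)$ comes to $q+1+gm$.

In his 1985 Harvard lectures, Serre asked whether, for fixed $g$, the \emph{defect} $q+1+gm-N_q(g)$ is bounded independently of $q$ (see \cite[\S4.3]{Se}, and also \cite{Me,BHLR}). It is bounded for $g\le 2$, by work of Deuring, Waterhouse and Serre.

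In genus three the difficulty is \emph{Serre's obstruction}. A geometrically indecomposable principally polarized abelian threefold over $\F_q$ is in general a Jacobian only up to a quadratic twist, and the twist turns a curve with very many points into one with very few.

\subsection*{Previous results}
To my knowledge, the best results in genus three were the following.
\begin{itemize}
\item For every $q$ there is a curve $C$ with $|\#C(\F_q)-q-1|\ge 3m-3$, with no control of the sign (Lauter, with an appendix by Serre \cite{La2}).
\item The defect is bounded in characteristic $3$ (Auer--Top \cite{AT}, Mestre \cite{Me}) and in characteristic $7$ \cite{Me}. It is zero for infinitely many odd powers of $2$ (Nart--Ritzenthaler \cite{NR}).
\item For $q=p^{2n}$ with $p$ odd, the defect is zero if $n$ is odd or $p\equiv3\pmod4$ (Ibukiyama \cite{Ib}; see also \cite{Me}).
\item For general $q$, and in particular for prime $q$, the known bound for the defect was $o(\sqrt q)$. The bound valid for all $q$ was $N_q(3)>q+1+4\sqrt q-32$ (Bergstr\"om--Howe--Lorenzo Garc\'ia--Ritzenthaler \cite{BHLR}).
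\item Superspecial hyperelliptic curves of genus three were known to exist for primes $p\geq 7$ in certain congruence classes, such as $p\equiv 3\pmod 4$ \cite{Oo}, and by computer search for $7\le p<10000$ \cite{OOKYN}. They do not exist for $p\le5$ \cite{Ek}.
\end{itemize}

\subsection*{New results}

\begin{theorem}\label{thm:defect}
For every prime power $q$,
\[
N_q(3)\ \ge\ q+1+3\lfloor 2\sqrt q\rfloor-72 .
\]
If $q$ is prime, then $72$ can be replaced by $36$.
\end{theorem}

Serre's obstruction vanishes for hyperelliptic curves. We deduce Theorem~\ref{thm:defect} from the following construction, which puts only a level structure on $E$.

\begin{theorem}\label{thm:family}
Let $E$ be an elliptic curve over a perfect field $k$ of characteristic $\ne2,3$, with $j(E)\ne1728,\,-3375$. Suppose that all points of $E[2]$ are $k$-rational, and that $E[3]$ has a Galois-equivariant automorphism $\gamma$ with $\gamma^2=-1$. Then there is a geometrically hyperelliptic curve of genus three over $k$ whose Jacobian is $k$-isogenous to $E^3$.
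\end{theorem}

The construction also gives exact values of $N_q(3)$.

\begin{theorem}\label{thm:exact}
\leavevmode
\begin{enumerate}
\item[(a)] Let $p\ge5$, and let $a$ be an integer prime to $p$ with $D:=a^2-4q<0$. Assume that
\begin{equation}\label{eq:cond}
a\equiv q+1\pmod 4,\qquad D\equiv2\pmod 3\ \text{ or }\ 9\mid D,\qquad D\ne-16,-28 .
\end{equation}
Then there is a hyperelliptic curve over $\F_q$ with Weil polynomial $(T^2+aT+q)^3$. It has $q+1+3a$ rational points.
\item[(b)] The set of primes $p$ with $N_p(3)=p+1+3\lfloor2\sqrt p\rfloor$ has lower density at least $11/72$.
\item[(c)] For every prime $p\ge7$ there is a superspecial hyperelliptic curve of genus three in characteristic $p$. For every $n\geq1$ we have $N_{p^{2n}}(3)=p^{2n}+1+6p^n$.
\end{enumerate}
In all three parts the curves can be taken of the form $y^2=f(x)$ with $\deg f=7$.
\end{theorem}

For example, (a) with $q=419$ and $a=40$ gives $N_{419}(3)=540$. Models of degree $7$ are the input that \cite{HSM} requires to produce maximal singular space curves of geometric genus three.

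Let $N_q(3,\pi)$ be the largest number of rational points on a possibly singular curve of geometric genus three and arithmetic genus $\pi$.

\begin{corollary}\label{cor:sing}
For every $q$ and every $\pi$ with $3\le\pi\le3+\frac12(q^2-7q-3m)$,
\[
0\le (q+1+3m+\pi-3)-N_q(3,\pi)\le72 .
\]
If $q$ is one of the primes or squares in Theorem~\ref{thm:exact}\textup{(b), (c)}, then the Aubry--Perret bound is attained in geometric genus three if and only if $3\le\pi\le3+\frac12\bigl(q^2+5q-3m(m+1)\bigr)$.
\end{corollary}

In \S\ref{sec:A} we define a principally polarized quotient $A$ of $E^3$. Its definition was suggested by Mestre's plane quartics with $S_3$-symmetry \cite{Me}, whose Jacobians are glued along $3$-torsion; we combine such a gluing with a $(2,2,2)$-isogeny. In \S\ref{sec:theta} we show that the theta divisor of $A$ is singular, and in \S\ref{sec:indec} that $A$ is indecomposable. The theorems are deduced in \S\ref{sec:proofs}. The family appears to conflict with a statement in \cite{GM}. We discuss this in \S\ref{sec:checks} and give two independent checks.

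\section{The abelian threefold}\label{sec:A}

Let $k$ be a perfect field of characteristic $\ne2,3$. Let $E/k$ be an elliptic curve with $E[2]=\{0,P_1,P_2,P_3\}\subset E(k)$, and let $\gamma$ be a Galois-equivariant automorphism of $E[3]$ with $\gamma^2=-1$. Since $X^2+1$ is irreducible over $\F_3$, the map $\gamma$ has trace $0$, determinant $1$ and no eigenvector. Over $\bar k$ there are six such $\gamma$, namely the elements of order four in $\mathrm{SL}_2(\F_3)$.

Define Galois-stable subgroups of $E^3$ by
\begin{align*}
K_2&=\langle P_1\rangle\times\langle P_2\rangle\times\langle P_3\rangle,\\
K_3&=\bigl\{(x_1,x_2,x_3)\in E[9]^3:\ 3x_1=3x_2=3x_3,\ \ x_1+x_2+x_3=(\gamma-1)(3x_1)\bigr\}.
\end{align*}
Put $K=K_2\oplus K_3$ and $A=A(E,\gamma)=E^3/K$, and let $\phi\colon E^3\to A$ be the quotient map. Let $\lambda_0$ be the product polarization of $E^3$.

\begin{lemma}\label{lem:pol}
There is a unique principal polarization $\lambda$ on $A$ with $\phi^*\lambda=18\lambda_0$. It is defined over $k$.
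\end{lemma}

\begin{proof}
The elements of $K_3$ are the triples
\begin{equation}\label{eq:K3}
(y+\xi_1,\,y+\xi_2,\,y+\xi_3),\qquad y\in E[9],\quad \xi_i\in E[3],\quad \textstyle\sum\xi_i=(1+\gamma)(3y).
\end{equation}
There are $81^2$ choices of $(y,\xi_1,\xi_2,\xi_3)$, and each element arises nine times. Hence $\#K_3=9^3$ and $\#K=18^3$.

Take two elements as in \eqref{eq:K3}, and put $t=3y$ and $t'=3y'$. Their Weil pairing is
\begin{align*}
\prod_i e_9(y+\xi_i,\,y'+\xi_i')&=e_3(t,t')\;e_3\bigl((1+\gamma)t,t'\bigr)\;e_3\bigl(t,(1+\gamma)t'\bigr)\\
&=e_3(t,t')^{3+\tr\gamma}=1 .
\end{align*}
The group $K_2$ is clearly isotropic. So $K$ is a maximal isotropic subgroup of $E^3[18]=\ker(18\lambda_0)$, and $18\lambda_0$ descends to a principal polarization \cite[\S23]{Mu}. The descent is unique, hence defined over $k$.
\end{proof}

\section{The theta divisor is singular}\label{sec:theta}

\begin{proposition}\label{prop:sing}
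The theta divisor of $(A,\lambda)_{\bar k}$ is not smooth.
\end{proposition}

We first prove this for $k=\C$, in four steps, and then specialize.

\subsection*{Step 1: lattices}
Write $E=\C/\Omega$. Let $\hh(z,w)=z\bar w/\mathrm{covol}(\Omega)$, so that $\langle z,w\rangle:=\operatorname{Im}\hh(z,w)$ is unimodular on $\Omega$. We view $\gamma$ as acting on $\Omega/3\Omega\cong E[3]$.

Let $\Omega_i\subset\frac12\Omega$ be the preimage of $\langle P_i\rangle$, and let $M=\Omega_1\oplus\Omega_2\oplus\Omega_3\subset\C^3$. Put
\[
\HH(z,w)=2\sum_{i=1}^3\hh(z_i,w_i),\qquad \Psi=\operatorname{Im}\HH,\qquad \delta(z)=(z,z,z).
\]
The form $\Psi$ is unimodular on $M$.

Let $\Lambda$ be three times the preimage of $K$ in $\C^3$. By \eqref{eq:K3},
\begin{equation}\label{eq:Lambda}
\Lambda=\bigl\{\mu+\tfrac13\delta(\ell):\ \mu\in M,\ \ell\in\Omega,\ \ 4(\mu_1+\mu_2+\mu_3)\equiv(1+\gamma)\ell \bmod 3\Omega\bigr\}.
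\end{equation}
(The factor $4\equiv1 \bmod 3$ only clears the denominator $2$.) Then $(A,\lambda)\cong(\C^3/\Lambda,\HH)$, so $\Psi$ is also unimodular on $\Lambda$. Moreover $3\Lambda\subset M$, and $\mu+\frac13\delta(\ell)\mapsto\ell$ identifies $\Lambda/(\Lambda\cap M)$ with $\Omega/3\Omega$.

We use canonical theta functions \cite[\S\S2.2, 3.2]{BL}. For $x\in\C^3$, define an operator on entire functions by
\[
(U_xf)(z)=\exp\bigl(-\pi\HH(z,x)-\tfrac\pi2\HH(x,x)\bigr)f(z+x).
\]
A direct calculation gives
\begin{equation}\label{eq:heis}
U_xU_y=e^{-\pi i\Psi(x,y)}U_{x+y}.
\end{equation}
Consider a lattice on which $\Psi$ is integral, with a semicharacter $\chi$; this means that $\chi(x+y)=\chi(x)\chi(y)(-1)^{\Psi(x,y)}$. The sections of the line bundle $L(\HH,\chi)$ are the entire functions $f$ with $U_xf=\chi(x)f$ for all $x$ in the lattice. The bundle is symmetric exactly when $\chi$ takes values in $\{\pm1\}$.

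\subsection*{Step 2: a theta function for $M$}
Let $\vartheta$ be the canonical theta function of $\C/\Omega$ with divisor $(0)$. It is odd, and its Hermitian form is $\hh$.

The set $\frac12\Omega\smallsetminus\Omega_i$ maps to a single point of order two on $\C/\Omega_i$. Let $f_i$ be the canonical theta function with this point as divisor, normalized by $f_i(0)=1$. Its Hermitian form is $2\hh$. Since the divisor is symmetric, the semicharacter takes values $\pm1$ and $f_i(-z)=\pm f_i(z)$. As $f_i(0)\neq 0$, the function $f_i$ is even.

Thus $\Phi(z)=f_1(z_1)f_2(z_2)f_3(z_3)$ is even, and
\[
U_\mu\Phi=\chi(\mu)\Phi\qquad(\mu\in M)
\]
for a semicharacter $\chi\colon M\to\{\pm1\}$. Note that $\chi(n\mu)=\chi(\mu)^n$ for $n\in\Z$.

\begin{lemma}\label{lem:quarter}
If $\ell\in\Omega\smallsetminus3\Omega$, then $(U_{\delta(\ell)/3}\Phi)(0)=\frac14$.
\end{lemma}

\begin{proof}
We first show that
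\begin{equation}\label{eq:dup}
f_1(z)f_2(z)f_3(z)=\Bigl(\frac{\vartheta(2z)}{2\vartheta(z)}\Bigr)^2 ,
\end{equation}
which is a form of the classical duplication formula. Each point of $\frac12\Omega\smallsetminus\Omega$ lies in exactly one $\Omega_i$. So both sides are entire, with double zeros on $\frac12\Omega\smallsetminus\Omega$ and no other zeros. After multiplication by $e^{-3\pi\hh(z,z)}$, both have $\Omega$-periodic absolute value. Their quotient is therefore entire and bounded, hence constant. Both sides equal $1$ at $z=0$, which proves \eqref{eq:dup}.

Put $\vartheta^*(z)=e^{-\pi\hh(z,z)/2}\vartheta(z)$. By \eqref{eq:dup},
\[
(U_{\delta(z)}\Phi)(0)=e^{-3\pi\hh(z,z)}f_1(z)f_2(z)f_3(z)=\Bigl(\frac{\vartheta^*(2z)}{2\vartheta^*(z)}\Bigr)^2 .
\]
The functional equation of $\vartheta$ reads $\vartheta^*(z+\ell)=\pm e^{\pi i\langle z,\ell\rangle}\vartheta^*(z)$. Take $z=-\ell/3$. Since $\langle \ell,\ell\rangle=0$ and $\vartheta^*$ is odd, we get $\vartheta^*(2\ell/3)=\pm\vartheta^*(\ell/3)\ne0$. The lemma follows.
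\end{proof}

\subsection*{Step 3: a theta function for $\Lambda$}
For $x\in\Lambda$ put $\chi'(x)=\chi(3x)\in\{\pm1\}$. Since $9\Psi\equiv\Psi \bmod 2$ on $\Lambda$, this is a semicharacter of $\Lambda$. It agrees with $\chi$ on $\Lambda\cap M$.

By \eqref{eq:heis}, $x\mapsto\chi'(x)U_x$ is an action of the group $\Lambda$, and $\Lambda\cap M$ fixes $\Phi$. Hence
\[
\Theta=\sum_{x\in\Lambda/(\Lambda\cap M)}\chi'(x)\,U_x\Phi
\]
is a section of $L(\HH,\chi')$ on $A$.

The function $\Theta$ is even, because $(U_x\Phi)(-z)=(U_{-x}\Phi)(z)$ and $\chi'(-x)=\chi'(x)$.

It is not identically zero. Indeed, for $\mu\in M$,
\[
U_\mu(U_x\Phi)=e^{-2\pi i\Psi(\mu,x)}\chi(\mu)\,U_x\Phi .
\]
Since $\Psi$ is unimodular on $M$, the nine summands are simultaneous eigenvectors of the operators $U_\mu$ with distinct systems of eigenvalues. So they are linearly independent. Therefore the zero divisor of $\Theta$ is a theta divisor of $(A,\lambda)$.

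\subsection*{Step 4: the value at the origin}
The group $\Lambda/(\Lambda\cap M)$ has odd order, so we may choose representatives in $2\Lambda$. Write them as $x=2\mu+\frac23\delta(\ell)$, with $(\mu,\ell)$ as in \eqref{eq:Lambda} and $\ell$ running over $\Omega/3\Omega$. For the trivial class take $\mu=0$ and $\ell=0$.

Then $\chi'(x)=1$ and $U_{2\mu}\Phi=\Phi$. Also
\[
\Psi\bigl(\tfrac23\delta(\ell),2\mu\bigr)=\tfrac23\bigl\langle\ell,\,4(\mu_1+\mu_2+\mu_3)\bigr\rangle,
\]
and by \eqref{eq:Lambda} the integer $\langle\ell,4(\mu_1+\mu_2+\mu_3)\rangle$ is congruent to $\langle\ell,\gamma\ell\rangle$ modulo $3$. With $\omega=e^{2\pi i/3}$, relation \eqref{eq:heis} gives
\[
U_x\Phi=\omega^{\langle\ell,\gamma\ell\rangle}\,U_{\delta(2\ell)/3}\Phi .
\]
By Lemma~\ref{lem:quarter},
\[
\Theta(0)=1+\frac14\sum_{0\ne\ell\in\Omega/3\Omega}\omega^{\langle\ell,\gamma\ell\rangle}.
\]

For $\ell\ne0$ the element $\langle\ell,\gamma\ell\rangle\in\F_3$ is nonzero, because $\gamma$ has no eigenvector. Replacing $\ell$ by $(1+\gamma)\ell$ multiplies it by $\det(1+\gamma)=-1$. So each of the values $\pm1$ occurs four times, and
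\[
\Theta(0)=1+\tfrac14\,(4\omega+4\omega^2)=0 .
\]
An even function that vanishes at $0$ vanishes there to order at least two. This proves Proposition~\ref{prop:sing} over $\C$. By the Lefschetz principle it holds in characteristic zero.

\subsection*{Positive characteristic}
We may assume that $k$ is algebraically closed of characteristic $p\ge5$. Lift $E$ to an elliptic curve $\mathcal E$ over the ring of Witt vectors $W(k)$. The group scheme $\mathcal E[18]$ is constant, so the $P_i$, $\gamma$ and $K$ all lift. We obtain an abelian scheme $\mathcal A=\mathcal E^3/K$.

After a finite extension $R$ of $W(k)$, the generic fibre has a theta divisor. Its closure $\mathcal D$ in the regular scheme $\mathcal A_R$ is a relative Cartier divisor. The homomorphism $\mathcal A_R\to\mathcal A_R^\vee$ defined by $\mathcal D$ pulls back to $18\lambda_0$ on the generic fibre, and hence over $R$. So the special fibre $\mathcal D_k$ is a theta divisor of $(A,\lambda)$.

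The non-smooth locus of $\mathcal D\to\operatorname{Spec}R$ is closed, and it meets the generic fibre by the case of characteristic zero. By properness it meets the special fibre. As $\mathcal D$ is flat over $R$, the divisor $\mathcal D_k$ is not smooth. \qed

\section{Indecomposability}\label{sec:indec}

Call $\gamma$ \emph{bad} if $(A(E,\gamma),\lambda)_{\bar k}$ is a product of principally polarized abelian varieties of smaller dimension.

\begin{proposition}\label{prop:indec}
If some $\gamma$ is bad, then $j(E)\in\{1728,-3375\}$. Moreover, at most two of the six $\gamma$ are bad, unless $k$ has characteristic $5$ or $7$ and $j(E)=-3375$.
\end{proposition}

We work over $\bar k$ and use two standard facts. First, $\Aut E$ is cyclic, of order $6$ if $j=0$, of order $4$ if $j=1728$, and of order $2$ otherwise. Second, $E$ has an endomorphism of degree $2$ and trace $\pm1$ if and only if $j(E)=-3375$. This is the invariant of the order of discriminant $-7$; in characteristic $p$ one uses Deuring's lifting theorem. Note that
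\[
3375=3^3\cdot5^3,\qquad 1728+3375=3^6\cdot7 .
\]
In particular, the two excluded curves are supersingular.

\begin{proof}
Suppose that $\gamma$ is bad. Since $\dim A=3$, one of the factors is an elliptic curve $F$. Identify each principally polarized variety with its dual. The inclusion $\iota\colon F\to A$ satisfies $\hat\iota\iota=1$, and $\phi\hat\phi=18$. So the homomorphism $u=(u_1,u_2,u_3)=\hat\phi\iota\colon F\to E^3$ satisfies
\[
\deg u_1+\deg u_2+\deg u_3=\hat uu=18,\qquad u(F[18])\subset\ker\phi=K .
\]
For $a,b\in\Hom(F,E)$ write $(a,b)=\tr(a\hat b)=\deg(a+b)-\deg a-\deg b$. Then $|(a,b)|\le2\sqrt{\deg a\deg b}$, with equality only if $a$ and $b$ are linearly dependent.

From $u(F[2])\subset K_2$ we get $u_i(F[2])\subset\langle P_i\rangle$. In particular every $\deg u_i$ is even.

From $u(F[9])\subset K_3$ we see that $u_i-u_j$ kills $F[3]$. So there are $d_{ij},b,a_i\in\Hom(F,E)$ with
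\[
u_i-u_j=3d_{ij},\qquad u_1+u_2+u_3=3b,\qquad a_i=u_i-b=\sum_{j\ne i}d_{ij}.
\]
The identity $\deg\sum u_i+\sum_{i<j}\deg(u_i-u_j)=3\sum\deg u_i$ gives
\begin{equation}\label{eq:six}
\deg b+\deg d_{12}+\deg d_{13}+\deg d_{23}=6 .
\end{equation}
The last condition in the definition of $K_3$ gives $b=(\gamma-1)u_i$ on $F[3]$. Then $a_i=-(1+\gamma)u_i$ on $F[3]$, and so
\begin{equation}\label{eq:gam}
b=(\gamma-1)u_i=-\gamma a_i\quad\text{on }F[3].
\end{equation}
Thus $b\hat a_i$ acts on $E[3]$ as $-(\deg a_i)\gamma$, which has trace zero. Since also $\deg(b+a_i)=\deg u_i$ is even, we have
\begin{equation}\label{eq:cong}
(b,a_i)\equiv0\pmod 3,\qquad (b,a_i)\equiv\deg b+\deg a_i\pmod 2 .
\end{equation}
All these conditions are invariant under renumbering.

\smallskip
\emph{Case 1: some $d_{ij}$ is zero,} say $d_{23}=0$. Then $u_2=u_3$ maps $F[2]$ into $\langle P_2\rangle\cap\langle P_3\rangle=0$, so $u_2=2v$ for some $v$. Put $d=d_{12}=d_{13}$. Then $a_2=-d$ and $b=2v+d$, so $\deg b\equiv\deg d\pmod 2$.

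By \eqref{eq:six}, $\deg b+2\deg d=6$, so $\deg d\in\{0,2\}$. If $d=0$, then $6=\deg b=4\deg v$, which is absurd. Hence $\deg b=\deg d=2$, and $4\deg v=\deg(b-d)=4-(b,d)$. With \eqref{eq:cong}, this shows that $(b,d)$ is divisible by $12$. As $|(b,d)|\le4$, it is zero, and $\deg v=1$.

Identify $F$ with $E$ so that $v=1$. From $\deg d=\deg(d+2)=2$ we get $\tr d=-2$. So $\epsilon=d+1$ satisfies $\epsilon^2=-1$, and $j(E)=1728$. Finally $b=1+\epsilon=\epsilon a_2$, so \eqref{eq:gam} gives $\gamma=-\epsilon$ on $E[3]$. At most two $\gamma$ arise in this case.

\smallskip
From now on all $d_{ij}$ are nonzero. Then $b\ne0$. Indeed, if $b=0$, every $u_i$ kills $F[3]$ by \eqref{eq:gam}. Then every $\deg u_i$ is divisible by $18$, so two of the $u_i$ vanish and some $d_{ij}=0$. By \eqref{eq:six}, the degrees of the $d_{ij}$ are therefore $(1,1,n)$ with $1\le n\le3$, or $(1,2,2)$.

\smallskip
\emph{Case 2: the degrees are $(1,1,n)$.} We may assume that $F=E$, $d_{12}=1$ and $d_{13}=\epsilon\in\Aut E$. Then $d_{23}=\epsilon-1$, and $t=\tr\epsilon=2-n$ lies in $\{-1,0,1\}$. We have
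\[
a_1=\epsilon+1,\qquad a_2=\epsilon-2,\qquad \deg b=\deg a_1=2+t,\qquad\deg a_2=5-2t .
\]
By \eqref{eq:cong}, $(b,a_1)$ is divisible by $6$, and its absolute value is at most $6$. If it were $\pm6$, then $b=\pm a_1$. By \eqref{eq:gam}, $\gamma$ would then have an eigenvector in $a_1(E[3])\ne0$. Hence $(b,a_1)=0$.

If $t=-1$, then $\epsilon$ has order $3$ and $b\hat a_1$ is an automorphism of order $4$. This is impossible.

If $t=1$, then $\deg a_2=3$, and the argument used for $a_1$ gives $(b,a_2)=0$. So $b$ is orthogonal to $1$ and to $\epsilon$. Then $b$ and $2\epsilon-1$ anticommute and both have square $-3$. Hence $\End(E)\otimes\Q$ is the quaternion algebra $(-3,-3)_\Q$, which is split at every prime $\ge5$. But a noncommutative $\End(E)\otimes\Q$ occurs only in characteristic $p>0$, and is ramified at $p$. This is again impossible.

If $t=0$, then $j(E)=1728$ and $\deg b=2$. By \eqref{eq:cong}, $(b,a_2)$ is an odd multiple of $3$. Its absolute value is at most $2\sqrt{10}$, so it is $\pm3$. Since $a_1-a_2=3$, we get $\tr b=\mp1$. So also $j(E)=-3375$, and the characteristic is $7$. This is one of the excluded curves.

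\smallskip
\emph{Case 3: the degrees are $(1,2,2)$.} We may assume that $F=E$, $d_{23}=1$, $d_{13}=\alpha$ and $d_{12}=\alpha-1$. From $\deg\alpha=\deg(\alpha-1)=2$ we get $\tr\alpha=1$, so $j(E)=-3375$. Here $\deg b=1$, and $a_1=2\alpha-1$ has square $-7\equiv-1\pmod3$.

Suppose that the characteristic is not $5$ or $7$. Then $\Aut E=\{\pm1\}$, so $b=\pm1$, and \eqref{eq:gam} gives $\gamma=\pm(2\alpha-1)$ on $E[3]$. An endomorphism of degree $2$ and trace $1$ is now determined by its kernel, so there are at most three of them. They come in pairs $\{\alpha,1-\alpha\}$, so there are exactly two. Hence $2\alpha-1$ is unique up to sign, and at most two $\gamma$ arise in this case.

\smallskip
Outside characteristic $7$ we have $1728\ne-3375$, so Cases 1 and 3 do not occur for the same $E$. This proves both assertions.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proposition}\label{prop:jac}
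If $\gamma$ is not bad, then $(A,\lambda)$ is $k$-isomorphic to the Jacobian of a geometrically hyperelliptic curve $C/k$ of genus three. If $k$ is finite, then $C$ has a model $y^2=f(x)$ with $\deg f=7$.
\end{proposition}

\begin{proof}
Over an algebraically closed field, an indecomposable principally polarized abelian threefold is the Jacobian of a smooth curve \cite{OU}. If that curve is not hyperelliptic, the theta divisor is isomorphic to its symmetric square, and so is smooth. By Proposition~\ref{prop:sing}, $(A,\lambda)_{\bar k}$ is therefore the Jacobian of a hyperelliptic curve.

A principally polarized abelian variety over $k$ that becomes a hyperelliptic Jacobian over $\bar k$ is the Jacobian of a curve over $k$, with no twist. This is Serre's descent theorem \cite[Appendix]{La1}, and it gives $C$.

Now let $k$ be finite, with Frobenius $\sigma$. We must find a rational Weierstrass point. Put $E_i=E/\langle P_i\rangle$. The isogeny $E_1\times E_2\times E_3\to A$ has odd degree and pulls $\lambda$ back to nine times the product polarization. So it identifies $A[2]$ with the orthogonal sum of the $E_i[2]$. Each $E_i$ has a rational point of order two. Hence $\sigma^2=1$ on $A[2]$, and either $\sigma=1$ on $A[2]$ or $e_2(x,\sigma x)=-1$ for some $x$.

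On the other hand, $A[2]$ is the group of even subsets of the eight Weierstrass points, modulo complements. The pairing is $(-1)^{\#(S\cap S')}$, and $S_8$ acts faithfully. So $\sigma^2$ fixes all the Weierstrass points. If $\sigma$ fixed none of them, it would act nontrivially on $A[2]$, and every $\sigma$-stable set $S\cap\sigma S$ would have even cardinality. This contradicts the previous paragraph.
\end{proof}

Theorem~\ref{thm:family} follows at once from Propositions~\ref{prop:indec} and~\ref{prop:jac}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
(a) Let $\varpi$ be a root of $T^2+aT+q$. For every order $\mathcal O$ of $\Q(\varpi)$ containing $\varpi$, there is an ordinary elliptic curve $E/\F_q$ with Frobenius $\varpi$ and $\End_{\F_q}E=\End_{\bar\F_q}E=\mathcal O$ \cite[Theorems 4.1 and 4.2]{Wa}.

The element $(\varpi-1)/2$ has trace $-(a+2)/2$ and norm $(q+1+a)/4$. Both are integers by \eqref{eq:cond}. If $\mathcal O$ contains this element, then $E[2]\subset E(\F_q)$.

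If $D\equiv2\pmod3$, take $\mathcal O=\Z[(\varpi-1)/2]$, which has discriminant $D/4$. Then $\mathcal O/3\mathcal O\cong\F_9$, and a square root of $-1$ in this field gives an equivariant $\gamma$. Since $D/4\ne-4,-7$, we have $j(E)\ne1728,-3375$. So $\gamma$ is not bad.

If $9\mid D$, take the maximal order. The conductor of $\Z[\varpi]$ is divisible by $3$, so $\varpi$ acts on $E[3]$ as a scalar. All six $\gamma$ are then equivariant. Since $E$ is ordinary, one of them is not bad, by Proposition~\ref{prop:indec}.

In both cases Proposition~\ref{prop:jac} gives the required curve.

\smallskip
(b) We apply (a) with $q=p\ge5$ and $a=m$, noting that $0<m<p$. The primes with $D\in\{-16,-28\}$ have the form $n^2+4$ or $n^2+7$, so they have density zero. The other conditions in \eqref{eq:cond} depend only on $p$ and $m$ modulo $36$.

By \cite[Theorem 2.1]{BKMST}, the sequence $\alpha\sqrt p+\beta p$ is uniformly distributed modulo $1$ for all real $\alpha\ne0$ and $\beta$. Take $\alpha\in\frac1{18}\Z$ and $\beta\in\frac1{36}\Z$. Weyl's criterion then shows that $\sqrt p/18$ is uniformly distributed modulo $1$ as $p$ runs through any reduced class modulo $36$. So along each such class, $m$ is equidistributed modulo $36$.

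The condition modulo $4$ holds for one class of $m$ out of four. If $p\equiv2\pmod3$, the condition on $D$ says $3\nmid m$, which gives six classes modulo $9$. If $p\equiv1\pmod3$, it says $3\mid m$ or $m^2\equiv4p\pmod9$, which gives five classes. The resulting density is
\[
\tfrac14\cdot\tfrac12\bigl(\tfrac69+\tfrac59\bigr)=\tfrac{11}{72}.
\]

(c) Let $p\ge11$. Choose $E/\F_{p^2}$ with Frobenius endomorphism $-p$ \cite[Theorem 4.1]{Wa}. Then $E[2]$ is rational and all six $\gamma$ are equivariant. Propositions~\ref{prop:indec} and~\ref{prop:jac} give a hyperelliptic curve $C/\F_{p^2}$ of genus three whose Jacobian has Frobenius $-p$. For $p=7$, the curve $y^2=x^7+x$ has the same property, since it is a quotient of the Hermitian curve $y^8=x^7+x$.

A curve over $\F_{p^2}$ with Frobenius $-p$ is superspecial \cite{Ek}. Over $\F_{p^{2n}}$ its Frobenius is $(-p)^n$, so either $C$ or its quadratic twist has $p^{2n}+1+6p^n$ points.
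\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
A hyperelliptic curve and its quadratic twist have $2(q+1)$ points in total, so $N_q(3)\ge q+1$. We may therefore assume that $m\ge25$ for the first assertion, and that $m\ge13$ for the second.

\smallskip
\emph{Characteristic $p\ge5$.} The congruence $a^2-4q\equiv2\pmod3$ holds for $a\equiv0\pmod 3$ if $q\equiv1\pmod3$, and for $a\equiv1\pmod 3$ if $q\equiv2\pmod3$. So the congruences in \eqref{eq:cond} hold on a whole class of $a$ modulo $12$.

The interval $[m-24,m-1]$ contains two integers of this class, and at least one of them is prime to $p$. Call it $a$. Then $|D|\ge m^2-(m-1)^2>28$. Theorem~\ref{thm:exact}(a) gives $N_q(3)\ge q+1+3(m-24)$.

If $q=p$, take the integer $a\in[m-12,m-1]$ of this class. It satisfies $0<a<p$ and $|D|\ge m^2-a^2\ge25$. Moreover $D=-28$ forces $m=13$, $a=12$ and $p=43$. For $p=43$ use $a=8$ instead, for which $D=-108$. In all cases $N_p(3)\ge p+1+3(m-12)$.

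\smallskip
\emph{Characteristic $3$.} The defect is at most $3$ for every power of $3$, by \cite[\S1, Corollaire]{Me}; see also \cite{AT}.

\smallskip
\emph{Characteristic $2$.} Following the approach of Nart and Ritzenthaler \cite{NR}, we use $(\Z/2)^2$-covers of the line. For $c\in\F_q^\times$, let $E_c$ be the genus one curve $Y^2+Y=x+c/x$. The curve $Y^2+Y=\alpha x+\beta/x$ is isomorphic to $E_{\alpha\beta}$. Squaring coordinates shows that $\#E_c(\F_q)=\#E_{c^2}(\F_q)$.

Choose $a\in[m-7,m]$ with $a\equiv-1\pmod8$. By \cite{Wa} there is an ordinary elliptic curve
\[
E\colon\ y^2+xy=x^3+ex^2+c^4\qquad(c\ne0)
\]
with $q+1+a$ points. This number is divisible by $8$, and the $2$-part of $E(\F_q)$ is cyclic. So $E$ has rational points of orders $4$ and $8$.

The point of order $2$ has $x=0$, and $x(2P)=x(P)^2+c^4/x(P)^2$. So the points of order $4$ have $x=c$, and a rational point of order $8$ has an abscissa $\xi$ with $\xi^2+c^4/\xi^2=c$. Then $\rho=\xi^2/c^2$ satisfies $\rho+\rho^{-1}=c^{-1}$. In particular $\rho\ne1$.

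Putting $Y=(y+c^2)/x$ turns the equation of $E$ into $Y^2+Y=x+c^2/x+e$. The rational point with $x=c$ shows that $e=Y_0^2+Y_0$ for some $Y_0\in\F_q$. Hence $E\cong E_{c^2}$.

Let $C$ be the smooth model of
\[
Y_1^2+Y_1=c\,(x+x^{-1}),\qquad Y_2^2+Y_2=c\,(\rho x+\rho^{-1}x^{-1}).
\]
Since $c^2(1+\rho)(1+\rho^{-1})=c$, its three quadratic subcovers are $E_{c^2}$, $E_{c^2}$ and $E_c$. The Jacobian of a $(\Z/2)^2$-cover of the line is isogenous to the product of the Jacobians of its quadratic subcovers. So $C$ has genus three and $q+1+3a\ge q+1+3m-21$ points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
We use the construction of \cite{AI}. Let $P$ be a smooth closed point of degree two on a curve. Replacing $\mathcal O_P$ by $\F_q+\mathfrak m_P$ raises both the arithmetic genus and the number of rational points by one.

A smooth curve $C$ of genus three has
\[
B_2=\tfrac12\bigl(\#C(\F_{q^2})-\#C(\F_q)\bigr)\ge\tfrac12(q^2-7q-3m)
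\]
closed points of degree two. The first assertion now follows from Theorem~\ref{thm:defect}.

If $C$ has $q+1+3m$ points, then its Weil polynomial is $(T^2+mT+q)^3$ \cite{Se}. So $B_2=\frac12\bigl(q^2+5q-3m(m+1)\bigr)$, and the construction attains the Aubry--Perret bound for $3\le\pi\le3+B_2$.

Conversely, suppose that a curve attains that bound. By \cite[Proposition 5.2]{AI}, its normalization has $q+1+3m$ points, and each singular point has $\delta$-invariant one and lies under a closed point of degree two. Hence $\pi-3\le B_2$.
\end{proof}

\section{The family in moduli, and two checks}\label{sec:checks}

Nothing in this section is used in the proofs above.

Over $\C$, the threefolds $A(E,\gamma)$ trace out a modular curve that lies generically in the hyperelliptic locus of $\mathcal A_3$. By results of Lu and Zuo \cite[\S1]{LZ}, no such family of curves exists in genus $g\ge4$. So the method does not extend directly, and Serre's question for $g\geq4$ is not addressed here.

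Grushovsky and M\"oller \cite[Theorem 1.2]{GM} state that every non-complete Kuga curve lying generically in the hyperelliptic locus of $\mathcal A_3$ has degeneration of type $\sigma_{1+1}$, which has toric rank two. Our family degenerates with toric rank three, so it appears to be an exception to that statement. I have not located the source of the discrepancy. For this reason I record two checks that do not use the argument of \S\ref{sec:theta}.

\subsection*{Fourier expansion}
Take $\Omega=\Z+\Z\tau$. For a suitable $\gamma$ and a suitable symplectic basis, the period matrix of $A$ is $\frac16(\tau L+B)$, where
\[
L=\begin{pmatrix}2&1&1\\1&3&0\\1&0&3\end{pmatrix},\qquad
B=\begin{pmatrix}3&-2&1\\-2&-2&-2\\1&-2&1\end{pmatrix}.
\]
Write $L[n]=n^{\mathsf T}Ln$ and $\zeta=e^{2\pi i/48}$. The even theta constant with characteristic $\left[\begin{smallmatrix}0&1&1\\0&1&1\end{smallmatrix}\right]$ is
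\[
\sum_{n_1\text{ even},\ n_2,n_3\text{ odd}}\zeta^{B[n]+12(n_2+n_3)}\,e^{2\pi i\tau L[n]/48}.
\]
Its first coefficients, for $L[n]=6$, $14$ and $22$, are
\[
2(\zeta^3+\zeta^{19}+\zeta^{35}),\qquad 2(\zeta^3+\zeta^{27}),\qquad 4(\zeta^3+\zeta^{27}).
\]
All three vanish, as \S\ref{sec:theta} predicts.

\subsection*{An equation}
Fourier expansions of theta gradients lead to the following model of $C$ up to twist. I state it without proof. Let $j(E)=1728(1-r^2)^3$ and $s^2=-3(r^4-3r^2+3)$, and let $w$ run over the three roots of $3w^3-3rw^2+3w-r$. The model is
\[
y^2=x\prod_w\Bigl((1-w+2w^2)^2x^2+\frac{2sw(1-w^2)(1+3w^2)^2}{3(1+3w^4)}\,x+(1+w+2w^2)^2\Bigr).
\]
Over $\F_{41}$ take $(r,s)=(4,8)$. Then $j(E)=66^3$, so $E$ has trace $\pm10$, and the model is
\[
y^2=x(x^2+5x+1)(x^2+3x+4)(x^2-10x-4).
\]
The right side vanishes at $x=0,12,24$, and is a non-square only at $x=4,20,30,35$. So the curve has $72=41+1+3\cdot10$ rational points, as expected for a Jacobian isogenous to $E^3$.

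\end{document}
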